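\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\HH}{\mathcal H}
\newcommand{\N}{\mathbb N}
\newcommand{\C}{\mathbb C}
\newcommand{\cc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsc}{\overline{\A_{sa}^m}}

\begin{document}

\title[Monotone limits and scattered $C^*$-algebras]{Monotone limits, universal measurability and scattered $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
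We solve a problem of Akemann and Pedersen from 1973: the limits of bounded increasing nets of self-adjoint elements of a $C^*$-algebra need not form a norm closed subset of the bidual. The example is a scattered $C^*$-algebra of Cantor-Bendixson height two and density $\aleph_2$. Both parameters are optimal. The set is closed for algebras of height one, and we prove that it is closed for every $C^*$-algebra of density at most $\aleph_1$, extending a theorem of L.~G.~Brown on separable algebras. We also answer negatively Pedersen's question whether the universally measurable elements always form a Jordan algebra. They do so in $\A\otimes\K(\HH)$ for all Hilbert spaces $\HH$ exactly when $\A$ is scattered. No additional set-theoretic axioms are used.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and goals}
A bounded real function on a compact Hausdorff space is lower semicontinuous if and only if it is the limit of an increasing net of continuous functions. In 1972 Pedersen (\cite{ped72}) based a noncommutative measure theory on this description. For a $C^*$-algebra $\A$ and $S\subseteq\A_{sa}$, let $S^m$ be the set of limits in $\A^{**}$ of bounded increasing nets from $S$. The elements of $\A_{sa}^m$ take the place of lower semicontinuous functions.

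There is a second natural candidate: the elements of $\A^{**}_{sa}$ which are lower semicontinuous as functions on the quasi-state space. Akemann and Pedersen (\cite{ap}) proved that these form exactly the norm closure $\lsc$. They are called strongly lower semicontinuous. The two classes coincide in unital algebras. Whether they always coincide was left open.

\begin{question}[Akemann--Pedersen \cite{ap}]\label{q-ap}
Is $\A_{sa}^m$ norm closed for every $C^*$-algebra $\A$?
\end{question}

In \cite{brown88} Brown studied this question together with its positive version: does every positive element of $\lsc$ belong to $\A_+^m$? These are the strong cases of his questions (Q1) and (Q2). He proved that both answers are affirmative for separable $\A$. As far as we know, the general case has remained open.

Our approach comes from the work of Ghasemi and Koszmider (\cite{gk}). They consider the ideal $\I^{At}(\A)$ generated by the minimal projections and treat $\A\mapsto\A/\I^{At}(\A)$ as a Cantor-Bendixson derivative. The algebras exhausted by transfinitely many derivations are the scattered ones, and the number of steps needed is the height. This allows one to design an algebra layer by layer from a combinatorial object, such as an almost disjoint family. We use it with three aims: a) to answer both of the above questions negatively; b) to find the least height and the least density of a counterexample; c) to settle a related problem of Pedersen on measurability.

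\subsection{Semicontinuity and the Cantor-Bendixson height}
A scattered algebra is called fully noncommutative in \cite{gk} if each of its Cantor-Bendixson layers is the algebra of all compact operators on some Hilbert space.

\begin{theorem}\label{main}
There is a fully noncommutative scattered $C^*$-algebra $\A$ of height $2$ and density $\aleph_2$, and an element $h$ in the norm closure of $\A_+^m$, such that $h\notin\A_{sa}^m$.
\end{theorem}

The proof is in Section 6, where we also obtain subhomogeneous, stable and simple examples. The algebra is modeled on the noncommutative $\Psi$-space of Theorem 7.8 of \cite{gk}. There the second layer is lifted to projections whose products have finite rank. Here the products are compact but can have infinite rank, and $h$ has small eigenvalues which magnify these overlaps. Twisting an almost disjoint family inside matrix blocks is an idea of Akemann and Doner (\cite{ad}).

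Neither parameter in Theorem \ref{main} can be lowered.

\begin{theorem}\label{positive}
Suppose that $\A$ has density at most $\aleph_1$, or that $\A=\I^{At}(\A)$. Then $\A_{sa}^m$ is norm closed, and each of its positive elements belongs to $\A_+^m$.
\end{theorem}

Section 3 contains the tools for this theorem. Its first part consists of approximation results of the kind developed in \cite{brown88}, for which we include proofs. The additional step is Proposition \ref{extension}, which improves an entire increasing sequence of minorants at once. Section 4 iterates it $\omega_1$ times. The same threshold between $\aleph_1$ and $\aleph_2$ was found by Farah and Katsura for matricial algebras (\cite{fk}) and by Bice and Koszmider for $\ll$-increasing approximate units (\cite{bk}).

Under the continuum hypothesis, Theorem \ref{positive} covers all $C^*$-algebras acting on a separable Hilbert space. We do not know whether it is consistent that a counterexample acts on such a space.

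\subsection{Universally measurable elements}

\begin{definition}[\cite{ped72}, Section 4.3 of \cite{pedersen}]
An element $x\in\A^{**}_{sa}$ is universally measurable if for every state $\varphi$ and every $\eps>0$ there are $h,k\in\A_{sa}^m$ such that $-k\leq x\leq h$ and $\varphi(h+k)<\eps$. The set of these elements is denoted by $\U(\A)$.
\end{definition}

It is immediate that $\U(\A)$ is a real vector space. Pedersen left open whether it is a Jordan algebra, that is, whether it is closed under squaring. Brown (\cite{brown14}) found large $C^*$-algebras whose self-adjoint parts lie in $\U(\A)$, but we are not aware of an answer to the question itself. In Section 5 we prove the following.

\begin{theorem}\label{measurable}
For a $C^*$-algebra $\A$ the following are equivalent:
\begin{enumerate}
\item $\A$ is scattered.
\item For every Hilbert space $\HH$, all self-adjoint elements of $(\A\otimes\K(\HH))^{**}$ are universally measurable.
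\item $\U(\A\otimes\K(\ell_2(\cc)))$ is a Jordan algebra.
\end{enumerate}
In particular, $\U(C([0,1])\otimes\K(\ell_2(\cc)))$ is not a Jordan algebra.
\end{theorem}

Nonseparability is needed here as well (Proposition \ref{separable}).

\subsection{Notation and terminology}
Our reference for $C^*$-algebras is \cite{pedersen}. We identify scalars with multiples of the unit of $\A^{**}$. Functionals and representations of $\A$ are extended normally to $\A^{**}$ without a change of notation. The quasi-state space $Q(\A)$ is the weak$^*$ compact set of positive functionals of norm at most one. The positive and negative parts of $a\in\A_{sa}$ are $a_+$ and $a_-$. The density of $\A$ is the least size of a norm dense subset, $\cc$ is the cardinality of the continuum, and $\N=\{1,2,\dots\}$.

``Directed'' means upward directed, so $S^m$ is the set of suprema in $\A^{**}$ of bounded directed subsets of $S$. Both $\A_{sa}^m$ and $\lsc$ are convex cones containing $\A_{sa}$. In particular, they are invariant under translation by elements of $\A_{sa}$.

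\section{The commutative case}

If $\A$ is commutative and $a,b\in\A_{sa}$ lie below $h$, then so does $\max(a,b)$. Thus the minorants of $h$ in $\A$ are automatically directed, and Question \ref{q-ap} only asks whether there are enough of them. We will see that there are enough minorants in every $C^*$-algebra (Lemmas \ref{enough} and \ref{minorant}). What is lost is directedness, because noncommuting operators rarely have a least upper bound (\cite{kadison}). Similarly, the usual proof that squares of measurable functions are measurable truncates and squares the semicontinuous bounds. Neither operation preserves the order of operators.

We will use two classical facts. The first is a form of Dini's theorem, which follows at once from compactness.

\begin{lemma}\label{dini}
Suppose that $(f_j)$ is an increasing net of continuous real functions on a compact space and $\sup_jf_j>t$ at every point. Then there is $j$ such that $f_j>t$ at every point.
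\end{lemma}

The second is the simplest case of the free set theorems of Sierpi\'nski and Kuratowski.

\begin{lemma}\label{free}
Suppose that $X,Y$ are disjoint sets of cardinality $\aleph_2$ and that $C_\lambda\subseteq X\cup Y$ is countable for each $\lambda\in X\cup Y$. Then there are $x\in X$ and $y\in Y$ such that $y\notin C_x$ and $x\notin C_y$.
\end{lemma}

\begin{proof}
Take $X_0\subseteq X$ of cardinality $\aleph_1$. Choose $y\in Y\setminus\bigcup_{x\in X_0}C_x$, and then $x\in X_0\setminus C_y$.
\end{proof}

\section{Minorants of semicontinuous elements}

Throughout this section $\A$ is an arbitrary $C^*$-algebra.

\subsection{From approximate to exact inequalities}

\begin{lemma}\label{approximate}
Suppose that $h\in\lsc$ and $\eps>0$. For $i=1,\dots,n$ let $b_i\in\A_{sa}$ and $\lambda_i\geq0$ satisfy $b_i\leq h+\lambda_i$. Then there is $c\in\A_{sa}$ such that $c\leq h+\eps$ and $b_i\leq c+\lambda_i+\eps$ for all $i$.
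\end{lemma}

\begin{proof}
Take $g\in\A_{sa}^m$ with $\|g-h\|\leq\eps/2$ and a net $(c_j)$ in $\A_{sa}$ increasing to $g$. Then $c_j\leq h+\eps$ for all $j$. For each $\varphi\in Q(\A)$,
\[\sup_j\varphi(c_j-b_i)=\varphi(g-b_i)>-\lambda_i-\eps.\]
By Lemma \ref{dini}, for large $j$ we have $\varphi(c_j-b_i)>-\lambda_i-\eps$ for all $\varphi\in Q(\A)$ and all $i$. Let $c$ be such a $c_j$.
\end{proof}

\begin{lemma}\label{perturbation}
Suppose that $x,y\in\A_+$, $\delta>0$ and $x\leq y+\delta$. Then there is $x'\in\A$ such that $0\leq x'\leq y$ and $\|x-x'\|\leq2\sqrt{\delta\|x\|}$.
\end{lemma}

\begin{proof}
Put $g=y^{1/2}(y+\delta)^{-1/2}\in\A$ and $x'=gxg$. Then $0\leq x'\leq g(y+\delta)g=y$. Moreover,
\[\|x^{1/2}(1-g)\|^2\leq\|(y+\delta)(1-g)^2\|\leq\sup_{t\geq0}\big(\sqrt{t+\delta}-\sqrt t\big)^2=\delta.\]
The estimate follows from $x-x'=(1-g)x+gx(1-g)$.
\end{proof}

\begin{lemma}\label{exact}
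Suppose that $h\in\lsc$ is positive, $b\in\A_{sa}$, $\lambda\geq0$ and $b\leq h+\lambda$. For every $\eps>0$ there is $a\in\A$ such that $0\leq a\leq h$ and $b\leq a+\lambda+\eps$.
\end{lemma}

\begin{proof}
First let $d\in\A_{sa}$ and $\mu\geq0$ satisfy $d\leq h+\mu$, and let $\eta>0$. Lemma \ref{approximate}, applied to $d$ and $0$, gives $c\in\A_{sa}$ with $-\eta\leq c\leq h+\eta$ and $d\leq c+\mu+\eta$. Since $c\leq c_+\leq c+\eta$, we get
\begin{equation}\label{step}
c_+\leq h+2\eta,\qquad d\leq c_++\mu+\eta.
\end{equation}

Put $M=\|h\|+1$. Choose $\delta\in(0,1]$ with $\delta+6\sqrt{\delta M}\leq\eps$, and let $\delta_n=4^{-n}\delta$ for $n\geq0$. Using \eqref{step} with $d=b$, $\mu=\lambda$ and $\eta=\delta/2$, we find $a_0\in\A_+$ with $a_0\leq h+\delta_0$ and $b\leq a_0+\lambda+\delta$.

Suppose that $a_n\in\A_+$ satisfies $a_n\leq h+\delta_n$, so that $\|a_n\|\leq M$. Use \eqref{step} with $d=a_n$, $\mu=\delta_n$ and $\eta=\delta_n/8$. This gives $c_+\leq h+\delta_{n+1}$ with $a_n\leq c_++2\delta_n$. Lemma \ref{perturbation} now yields $a_{n+1}\in\A$ such that
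\[0\leq a_{n+1}\leq c_+\leq h+\delta_{n+1},\qquad\|a_n-a_{n+1}\|\leq3\sqrt{\delta_nM}.\]
The sequence $(a_n)$ converges in norm. Its limit $a$ satisfies $0\leq a\leq h$ and $\|a-a_0\|\leq6\sqrt{\delta M}$, so $b\leq a+\lambda+\eps$.
\end{proof}

\begin{lemma}\label{enough}
Suppose that $h\in\lsc$ is positive and that $s\in\A^{**}_{sa}$ majorizes every $a\in\A$ with $0\leq a\leq h$. Then $h\leq s$.
\end{lemma}

\begin{proof}
Given $\lambda>0$, take $g\in\A_{sa}^m$ with $\|g-h\|\leq\lambda$ and a net $(c_j)$ in $\A_{sa}$ increasing to $g$. As $c_j\leq h+\lambda$, Lemma \ref{exact} gives $c_j\leq s+2\lambda$ for each $j$. Hence $h\leq g+\lambda\leq s+3\lambda$.
\end{proof}

\begin{lemma}\label{minorant}
For every $h\in\lsc$ there is $c\in\A_+$ such that $h+c\geq0$.
\end{lemma}

\begin{proof}
Suppose that $k\in\lsc$ and $k\geq-\delta$, where $\delta>0$. Lemma \ref{approximate}, applied to the element $0$, gives $d\in\A_{sa}$ with $-3\delta/2\leq d\leq k+\delta/2$. Then $\|d_-\|\leq3\delta/2$ and $k+d_-\geq d_+-\delta/2\geq-\delta/2$. Start with $k=h$ and repeat this step, replacing $k$ by $k+d_-$ and $\delta$ by $\delta/2$. The corrections form a norm convergent series, whose sum is the required $c$.
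\end{proof}

\subsection{Improving an increasing sequence}

\begin{proposition}\label{extension}
Suppose that $h\in\lsc$ and that $0\leq a_1\leq a_2\leq\dots\leq h$, where $a_n\in\A$. Let $b\in\A_{sa}$ satisfy $b\leq h$, and let $\eps>0$. Then there are $u_n\in\A$ such that
\[u_1\leq u_2\leq\dots\leq h,\qquad a_n\leq u_n\ \text{ for all }n,\qquad b\leq u_1+\eps.\]
\end{proposition}

\begin{proof}
Call a finite sequence $(u_1,\dots,u_n)$ in $\A_{sa}$ admissible if $u_1\leq\dots\leq u_n\leq h$ and $a_i\leq u_i$ for $i\leq n$. We claim that, given such a sequence and $\eta>0$, there is an admissible $(u'_1,\dots,u'_{n+1})$ with $\|u_i-u_i'\|\leq\eta$ for $i\leq n$.

Put $M=\|h\|+1$. Choose $\delta_{n+1}>0$ so small that the numbers $\delta_i=2\sqrt{M\delta_{i+1}}$, for $i=n,\dots,1$, are all at most $\eta$. The element $h-a_{n+1}$ is positive, belongs to $\lsc$, and majorizes $u_n-a_{n+1}$. Applying Lemma \ref{exact} to it and adding $a_{n+1}$ back, we obtain $u'_{n+1}\in\A$ with
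\[a_{n+1}\leq u'_{n+1}\leq h,\qquad u_n\leq u'_{n+1}+\delta_{n+1}.\]

We continue downwards. Suppose that $a_{i+1}\leq u'_{i+1}$ and $u_i\leq u'_{i+1}+\delta_{i+1}$. The elements $x=u_i-a_i$ and $y=u'_{i+1}-a_i$ are positive, $\|x\|\leq M$, and $x\leq y+\delta_{i+1}$. Take $x'$ from Lemma \ref{perturbation} and put $u_i'=a_i+x'$. Then
\[a_i\leq u_i'\leq u'_{i+1},\qquad\|u_i-u_i'\|\leq\delta_i.\]
If $i>1$, it follows that $u_{i-1}\leq u_i\leq u_i'+\delta_i$, so the next step is possible. This proves the claim.

Lemma \ref{exact}, applied to $h-a_1$ and $b-a_1$, gives an admissible sequence $(u_1)$ with $b\leq u_1+\eps/2$. Use the claim repeatedly, with $\eta=2^{-n-1}\eps$ when passing from length $n$ to length $n+1$. Each coordinate converges in norm, and the first one moves by at most $\eps/2$ in total. The limits have the required properties.
\end{proof}

\section{Algebras of density at most $\aleph_1$ or of height one}

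\begin{proof}[Proof of Theorem \ref{positive}]
By Lemma \ref{minorant} and translation invariance, it is enough to show that every positive $h\in\lsc$ belongs to $\A_+^m$.

If $\A=\I^{At}(\A)$, then $\A$ is isomorphic to a $C^*$-algebra of compact operators (Theorem 1.2 of \cite{gk}), and so it is an ideal of $\A^{**}$. For an increasing approximate unit $(e_j)$ of $\A$, the elements $h^{1/2}e_jh^{1/2}$ lie in $\A_+$ and increase to $h$.

Now suppose that the density of $\A$ is at most $\aleph_1$. Put $S=\{a\in\A:0\leq a\leq h\}$ and fix a dense $S_0\subseteq S$ of cardinality at most $\aleph_1$. List all elements of $S_0\times\{1/n:n\in\N\}$ as $(b_\alpha,\eps_\alpha)_{\alpha<\omega_1}$, allowing repetitions.

We define an increasing chain $(\D_\alpha)_{\alpha<\omega_1}$ of countable directed subsets of $S$. Let $\D_0=\{0\}$, and take unions at limit ordinals. Given $\D_\alpha$, choose a cofinal sequence $a_1\leq a_2\leq\dots$ in it. Let $(u_n)$ be obtained from Proposition \ref{extension} for this sequence, $b_\alpha$ and $\eps_\alpha$. Put
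\[\D_{\alpha+1}=\D_\alpha\cup\{u_n:n\in\N\}.\]
This set is directed, because $(u_n)$ is increasing and cofinal in it.

The union of the chain is a directed subset of $S$. Let $s\leq h$ be its supremum. By construction $b_\alpha\leq s+\eps_\alpha$ for every $\alpha$. Hence $s$ majorizes $S_0$, and therefore $S$. Lemma \ref{enough} gives $s=h$.
\end{proof}

\section{Universal measurability and scattered $C^*$-algebras}

We need the following facts about scattered algebras. An algebra is scattered if and only if it contains no copy of $C_0((0,1])$ (Theorem 1.4 of \cite{gk}). The bidual of a scattered algebra is a product of type $I$ factors (\cite{jensen}, Theorem 4.8 of \cite{gk}). The tensor product of two scattered algebras is scattered (\cite{chu}, Theorem 5.1 of \cite{gk}).

\begin{proposition}\label{all}
If $\B$ is scattered, then $\U(\B)=\B^{**}_{sa}$.
\end{proposition}

\begin{proof}
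Let $x\in\B^{**}_{sa}$, let $\varphi$ be a state, and let $\eps>0$. Put $M=2\|x\|+1$. As $\B^{**}$ is a product of type $I$ factors, there is a finite sum $p$ of pairwise orthogonal minimal projections of $\B^{**}$ such that $2M\varphi(1-p)<\eps$.

By Kadison's transitivity theorem (Section 2.7 of \cite{pedersen}), there is $a\in\B_{sa}$ with $ap=xp$ and $\|a\|\leq\|x\|+1$. Also, finite rank projections are closed, that is, $1-p\in\B_+^m$ (\cite{akemann}). Since $x-a=(1-p)(x-a)(1-p)$, the elements $h=a+M(1-p)$ and $k=-a+M(1-p)$ of $\B_{sa}^m$ satisfy $-k\leq x\leq h$ and $\varphi(h+k)<\eps$.
\end{proof}

In the other direction we sum the atoms of a copy of $C_0((0,1])$, moving each one in its own direction in the Hilbert space. Behind this is the classical function $t\mapsto\delta_t\in\ell_2([0,1])$, which is weakly but not strongly measurable (\cite{pettis}).

\begin{proposition}\label{square}
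Suppose that $\A$ is not scattered, and let $\B=\A\otimes\K(\ell_2(\cc))$. Then there is $y\in\U(\B)$ such that $y^2\notin\U(\B)$.
\end{proposition}

\begin{proof}
Fix a copy of $C_0((0,1])$ in $\A$, and put $T=[1/2,1]$. For $t\in T$ let $p_t\in\A^{**}$ be the projection corresponding to the characteristic function of $\{t\}$. These projections are pairwise orthogonal. Index the basis of $\ell_2(\cc)$ by $T\cup\{0\}$, and let $(e_{st})$ be the matrix units. In $\B^{**}=\A^{**}\overline\otimes B(\ell_2(\cc))$ define
\[y=\sum_{t\in T}y_t,\qquad\text{where }y_t=p_t\otimes(e_{0t}+e_{t0}).\]
The summands are self-adjoint contractions with orthogonal supports. So the sum converges strongly, and
\[y^2=\sum_{t\in T}p_t\otimes(e_{00}+e_{tt}).\]

\emph{The element $y$ is universally measurable.} The limit $w$ of a decreasing sequence $(w_n)$ in $\B_+$ belongs to $\U(\B)$: take $k=-w$ and $h=w_n$ for large $n$. Each $y_t$ is a difference of two such limits, because $e_{0t}+e_{t0}$ is a difference of two rank one projections. Hence $y_t\in\U(\B)$.

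Fix a state $\varphi$ of $\B$ and $\eps>0$. Choose a finite $F\subseteq T$ such that $\sum_{t\in T\setminus F}\varphi(1\otimes e_{tt})<\eps^2$, and put
\[d=1\otimes\Big(\eps e_{00}+\eps^{-1}\sum_{t\in T\setminus F}e_{tt}\Big).\]
Then $\varphi(d)<2\eps$. Using finite partial sums and an increasing approximate unit of $\A$, we see that $d\in\B_+^m$. Since $\pm(e_{0t}+e_{t0})\leq\eps e_{00}+\eps^{-1}e_{tt}$, we have
\[-d\leq\sum_{t\in T\setminus F}y_t\leq d.\]
Take $h,k\in\B_{sa}^m$ with $-k\leq\sum_{t\in F}y_t\leq h$ and $\varphi(h+k)<\eps$. Then $-(k+d)\leq y\leq h+d$ and $\varphi(h+k+2d)<5\eps$.

\emph{The element $y^2$ is not universally measurable.} Let $Z$ be the set of those $\psi\in Q(\A)$ whose restriction to $C_0((0,1])$ is the evaluation at some point $\tau(\psi)\in T$. The set $Z$ is compact and consists of states, and $\tau:Z\to T$ is a continuous surjection. So there is a Radon probability measure $\nu$ on $Z$ whose image under $\tau$ is the normalized Lebesgue measure. Its barycenter $\varphi$ is a state of $\A$ with $\varphi(p_t)=0$ for every $t\in T$.

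For a state $\psi$ of $\A$, let $\psi'$ be its tensor product with the vector state of the basis vector indexed by $0$. Then $\psi'(y^2)=\sum_t\psi(p_t)$. This number is $1$ for $\psi\in Z$, and it is $0$ for $\psi=\varphi$.

Suppose that $h,k\in\B_{sa}^m$ and $-k\leq y^2\leq h$. Then $\varphi'(k)\geq0$. Let $(b_j)$ be a net in $\B_{sa}$ increasing to $h$, and let $\eps>0$. By Lemma \ref{dini}, there is $j$ such that $\psi'(b_j)>1-\eps$ for all $\psi\in Z$. Integrating with respect to $\nu$, we get $\varphi'(h)\geq\varphi'(b_j)\geq1-\eps$. Thus $\varphi'(h+k)\geq1$, and so $y^2\notin\U(\B)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{measurable}]
For (1) $\Rightarrow$ (2), apply Proposition \ref{all} to the scattered algebra $\A\otimes\K(\HH)$. The implication (2) $\Rightarrow$ (3) is trivial, and (3) $\Rightarrow$ (1) is Proposition \ref{square}.
\end{proof}

For completeness we treat the separable case, which may be known to specialists. Let $\A$ be separable, and let $\mathfrak B$ be the monotone sequential closure of $\A_{sa}$ in $\A^{**}_{sa}$. We use the following results from Section 4.5 of \cite{pedersen}. The set $\mathfrak B$ is the self-adjoint part of a unital $C^*$-algebra and is contained in $\U(\A)$. It contains the spectral projections of its elements and their central covers. Every GNS representation $\pi$ maps it onto $\pi(\A)''_{sa}$. Note also that $\A_{sa}^m\subseteq\mathfrak B$, since by separability each bounded directed subset of $\A_{sa}$ contains an increasing sequence with the same supremum.

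\begin{proposition}\label{separable}
If $\A$ is separable, then $\U(\A)$ is a Jordan algebra.
\end{proposition}

\begin{proof}
Let $x\in\U(\A)$, and let $\varphi$ be a state with GNS representation $\pi$. Choose $b\in\mathfrak B$ with $\pi(b)=\pi(x)$, and let $\psi$ be the composition of $\pi$ with a faithful normal state of $\pi(\A)''$. Take $h_n,k_n\in\A_{sa}^m$ such that $-k_n\leq x\leq h_n$ and $d_n=h_n+k_n$ satisfies $\psi(d_n)<2^{-n}$.

Put $s_N=1+\sum_{n\leq N}d_n$. Let $w\in\mathfrak B$ be the limit of the decreasing sequence $(s_N^{-1})$, and let $e$ be the kernel projection of $w$. By the Cauchy--Schwarz inequality,
\[\psi(e)^2\leq\psi(s_N)\psi(es_N^{-1}e)\leq2\psi(es_N^{-1}e)\to0,\]
so $\pi(e)=0$. Also $w^{1/2}s_Nw^{1/2}\leq1$ for all $N$, so $w^{1/2}d_nw^{1/2}\to0$ weakly.

Let $z\in\mathfrak B$ be the supremum of the central covers of $e$ and of the supports of all $(h_n-b)_-$ and $(b+k_n)_-$. Then $\pi(z)=0$. In the summand $(1-z)\A^{**}$ both $x$ and $b$ lie between $-k_n$ and $h_n$, so there $-d_n\leq x-b\leq d_n$. Therefore $(1-z)w^{1/2}(x-b)w^{1/2}=0$. Since $e\leq z$, it follows that $(1-z)(x-b)=0$.

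Consequently $b^2-Mz\leq x^2\leq b^2+Mz$, where $M=\|x\|^2+\|b\|^2$. Both bounds belong to $\U(\A)$, and $\varphi$ takes the same value on them. This gives the semicontinuous bounds required for $x^2$ at $\varphi$.
\end{proof}

\section{A construction of height two}

We now prove Theorem \ref{main}. Let $e_1,e_2,e_3$ be the standard basis of $\C^3$. For $k\in\N$ let $P_k$ and $Q_k$ be the projections onto the lines spanned by $e_1+e_3/k$ and $e_2+e_3/k$, respectively. Then $\|P_kQ_k\|=1/(k^2+1)$.

Fix disjoint sets $X,Y$ of cardinality $\aleph_2$, and put $\Lambda=X\cup Y$. Let
\[\HH=\bigoplus_{(x,y,k)\in X\times Y\times\N}\HH_{x,y,k},\qquad\HH_{x,y,k}=\C^3.\]
We call the summands blocks. For $x\in X$, let $E_x$ be the projection which acts as $P_k$ on every block $\HH_{x,y,k}$ and vanishes on the blocks with another first index. For $y\in Y$, let $E_y$ act as $Q_k$ on every $\HH_{x,y,k}$ and vanish on the blocks with another second index. All these projections have rank $\aleph_2$. Choose isometries $V_\lambda:\ell_2(\omega_2)\to\HH$ with $V_\lambda V_\lambda^*=E_\lambda$, and put $T_{\mu\nu}=V_\mu V_\nu^*$. Define $\A$ to be the closed linear span of
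\[\K(\HH)\cup\{T_{\mu\nu}:\mu,\nu\in\Lambda\}.\]

\begin{lemma}\label{structure}
$\A$ is a $C^*$-algebra of density $\aleph_2$ with $\I^{At}(\A)=\K(\HH)$. There is a surjective $*$-homomorphism $q:\A\to\K(\ell_2(\Lambda))$ with kernel $\K(\HH)$ which sends each $T_{\mu\nu}$ to the matrix unit $e_{\mu\nu}$. In particular, $\A$ is scattered, fully noncommutative and of height $2$.
\end{lemma}

\begin{proof}
Let $\mu\neq\nu$. If both are in $X$ or both are in $Y$, then $E_\mu E_\nu=0$. For $x\in X$ and $y\in Y$, the product $E_xE_y$ acts as $P_kQ_k$ on $\HH_{x,y,k}$ for $k\in\N$ and vanishes elsewhere, so it is compact. Thus $V_\mu^*V_\nu=V_\mu^*E_\mu E_\nu V_\nu$ is compact whenever $\mu\neq\nu$.

It follows that the $T_{\mu\nu}$ form a system of nonzero matrix units modulo $\K(\HH)$. Hence $\A$ is a $C^*$-algebra and $q$ exists. The ideal $\K(\HH)$ is essential, so it equals $\I^{At}(\A)$ by Theorem 1.2 of \cite{gk}. The density is $\aleph_2$ because $\dim\HH=|\Lambda|=\aleph_2$.
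\end{proof}

For $C\subseteq\Lambda$, let $\HH_C$ be the sum of the blocks $\HH_{x,y,k}$ with $x,y\in C$. Let $\A_C$ be the closed linear span of $\K(\HH_C)$ and of the operators $T_{\mu\nu}$ with $\mu,\nu\in C$. Every element of $\A$ belongs to $\A_C$ for some countable $C$. For $a\in\A$ we write $q_\lambda(a)$ for the diagonal entry of $q(a)$ at $\lambda$.

\begin{lemma}\label{compression}
Suppose that $a\in\A_C$, $x\in X$, $y\in Y$ and $k\in\N$. If $y\notin C$, then the compression of $a$ to $\HH_{x,y,k}$ is $q_x(a)P_k$. If $x\notin C$, then it is $q_y(a)Q_k$.
\end{lemma}

\begin{proof}
Assume that $y\notin C$; the other case is symmetric. It suffices to check the formula on the spanning elements. Both sides vanish for $a\in\K(\HH_C)$. The range of $V_\lambda$ is orthogonal to $\HH_{x,y,k}$ unless $\lambda\in\{x,y\}$. So for $a=T_{\mu\nu}$ with $\mu,\nu\in C$, both sides vanish unless $\mu=\nu=x$, in which case both equal $P_k$.
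\end{proof}

Now consider the matrices
\[h_k=\operatorname{diag}\Big(7,\,7,\,\frac7{6k^2}\Big).\]
For $v=e_1+e_3/k$ we have $\langle h_k^{-1}v,v\rangle=\frac17+\frac67=1$, so $vv^*\leq h_k$. Since $\|v\|\geq1$, this gives $P_k\leq h_k$. Likewise $Q_k\leq h_k$. Let $\pi$ denote the identity representation of $\A$ on $\HH$, and regard $q$ as a representation on $\ell_2(\Lambda)$.

\begin{lemma}\label{element}
There is $h$ in the norm closure of $\A_+^m$ such that $q(h)=1$ and $\pi(h)$ acts as $h_k$ on each block $\HH_{x,y,k}$.
\end{lemma}

\begin{proof}
For $r\in\N$, put $h_k^{(r)}=h_k$ if $k\leq r$, and $h_k^{(r)}=7(P_k+Q_k)$ if $k>r$. Both $h_k$ and $7(P_k+Q_k)$ converge to $\operatorname{diag}(7,7,0)$, so
\[\eps_r=\sup_k\|h_k^{(r)}-h_k\|\to0.\]
For a finite $F\subseteq\Lambda$ and $n\geq r$, let $a^{(r)}_{F,n}$ be the operator which acts on $\HH_{x,y,k}$ as
\[\begin{cases}h_k^{(r)}&\text{if }x,y\in F\text{ and }k\leq n,\\
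\chi_F(x)P_k+\chi_F(y)Q_k&\text{otherwise.}\end{cases}\]
It differs from $\sum_{\lambda\in F}E_\lambda$ on finitely many blocks only. Hence $a^{(r)}_{F,n}\in\A_+$ and $q(a^{(r)}_{F,n})=\sum_{\lambda\in F}e_{\lambda\lambda}$.

For fixed $r$ this net is bounded and increasing in $(F,n)$. Indeed, on a given block its value passes from $0$ to $P_k$ or $Q_k$, then possibly to $P_k+Q_k$, and finally to $h_k^{(r)}$. We always have $P_k,Q_k\leq h_k^{(r)}$. The value $P_k+Q_k$ occurs only if $k>n\geq r$, and then $P_k+Q_k\leq h_k^{(r)}$.

Let $g_r\in\A_+^m$ be the limit of this net. Then $q(g_r)=1$, and $\pi(g_r)$ acts as $h_k^{(r)}$ on $\HH_{x,y,k}$. For $n\geq r,s$ we have $\|a^{(r)}_{F,n}-a^{(s)}_{F,n}\|\leq\eps_r+\eps_s$, and so $\|g_r-g_s\|\leq\eps_r+\eps_s$. Let $h$ be the norm limit of $(g_r)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By Lemmas \ref{structure} and \ref{element}, it remains to show that $h\notin\A_{sa}^m$. Suppose that $h$ is the supremum of a directed set $\D\subseteq\A_{sa}$.

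Since $q(h)=1$, for each $\lambda\in\Lambda$ there is $a_\lambda\in\D$ with $t_\lambda=q_\lambda(a_\lambda)>15/16$. Choose countable sets $C_\lambda$ with $a_\lambda\in\A_{C_\lambda}$. By Lemma \ref{free}, there are $x\in X$ and $y\in Y$ such that $y\notin C_x$ and $x\notin C_y$. Let $a\in\D$ majorize $a_x$ and $a_y$, and let $b_k$ be the compression of $a$ to $\HH_{x,y,k}$. Lemma \ref{compression} and the inequality $a\leq h$ give
\begin{equation}\label{bounds}
t_xP_k\leq b_k,\qquad t_yQ_k\leq b_k,\qquad0\leq b_k\leq h_k.
\end{equation}

Write $b[v]=\langle bv,v\rangle$. Expanding the left-hand side, in which the terms mixing $e_3$ with $e_1$ or $e_2$ cancel, we obtain
\begin{multline}\label{identity}
b_k[e_1+ke_3]+b_k[e_2+ke_3]+b_k[e_1+e_2-ke_3]\\
=b_k[e_1]+b_k[e_2]+b_k[e_1+e_2]+3k^2b_k[e_3].
\end{multline}
We have $P_k[e_1+ke_3]=Q_k[e_2+ke_3]=4/(1+k^{-2})$. So by \eqref{bounds}, the lower limit of the left-hand side of \eqref{identity}, as $k\to\infty$, is at least
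\[4(t_x+t_y)>\frac{15}2.\]

On the other hand, $q(a)\leq1$, so the operator $(a-1)_+$ is compact. The copies of a fixed $v\in\C^3$ in the blocks $\HH_{x,y,k}$, $k\in\N$, form a weakly null sequence. Hence $\limsup_kb_k[v]\leq\|v\|^2$. Moreover, $3k^2b_k[e_3]\leq7/2$ by \eqref{bounds}. So the upper limit of the right-hand side of \eqref{identity} is at most
\[1+1+2+\frac72=\frac{15}2,\]
a contradiction.
\end{proof}

\begin{corollary}
The set $\B_{sa}^m$ can fail to be norm closed when $\B$ is
\begin{enumerate}
\item scattered, with all irreducible representations of dimension at most $3$;
\item scattered, fully noncommutative and stable;
\item simple.
\end{enumerate}
Also, there is a unital scattered $\B$ with a positive strongly lower semicontinuous element which is not in $\B_+^m$.
\end{corollary}

\begin{proof}
For (1), let $\B$ be the subalgebra of $\A$ consisting of the operators which leave every block invariant. It is scattered and embeds into a product of copies of $M_3$. It contains all the nets from Lemma \ref{element}, so $h\in\overline{\B_{sa}^m}$, while $h\notin\B_{sa}^m\subseteq\A_{sa}^m$.

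Next suppose that $\B\supseteq\A$ has a conditional expectation $\Phi$ onto $\A$. Then $h\in\overline{\B_{sa}^m}$. If $h$ were the supremum of a directed set $\D\subseteq\B_{sa}$, then $\Phi[\D]$ would have supremum $\Phi^{**}(h)=h$, which is impossible. Taking $\B=\A\otimes\K(\ell_2)$ proves (2), by Proposition 5.3 of \cite{gk}.

For (3), represent the unitization $\widetilde\A$ faithfully and unitally, with infinite multiplicity, on a Hilbert space $L$. Let $\mathcal T$ be the Toeplitz--Pimsner algebra of the bimodule $L\otimes\widetilde\A$. It has a conditional expectation onto $\widetilde\A$. Kumjian (\cite{kumjian}) proved that such an algebra is simple if the coefficient algebra and the Hilbert space are separable and the representation is faithful, with no nonzero compact operators in its range. Passing to separable subalgebras of $\widetilde\A$ and separable invariant subspaces of $L$, we see that $\mathcal T$ is the closure of a directed union of simple subalgebras, and so it is simple. Its hereditary subalgebra $\B=\overline{\A\mathcal T\A}$ is simple as well, and the expectation maps $\B$ onto $\A$.

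For the last statement take $\B=\widetilde\A$. The character of $\widetilde\A$ with kernel $\A$ vanishes on $h$. Hence every $a\in\widetilde\A$ with $0\leq a\leq h$ belongs to $\A$, and so $h\notin\B_+^m$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akemann} C. A. Akemann, \emph{The general Stone--Weierstrass problem}, J. Funct. Anal. 4 (1969), 277--294.

\bibitem{ad} C. A. Akemann, J. E. Doner, \emph{A nonseparable $C^*$-algebra with only separable abelian $C^*$-subalgebras}, Bull. London Math. Soc. 11 (1979), 279--284.

\bibitem{ap} C. A. Akemann, G. K. Pedersen, \emph{Complications of semicontinuity in $C^*$-algebra theory}, Duke Math. J. 40 (1973), 785--795.

\bibitem{bk} T. Bice, P. Koszmider, \emph{$C^*$-algebras with and without $\ll$-increasing approximate units}, arXiv:1707.09287.

\bibitem{brown88} L. G. Brown, \emph{Semicontinuity and multipliers of $C^*$-algebras}, Canad. J. Math. 40 (1988), 865--988.

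\bibitem{brown14} L. G. Brown, \emph{Large $C^*$-algebras of universally measurable operators}, Q. J. Math. 65 (2014).

\bibitem{chu} C.-H. Chu, \emph{Crossed products of scattered $C^*$-algebras}, J. London Math. Soc. (2) 26 (1982), 317--324.

\bibitem{fk} I. Farah, T. Katsura, \emph{Nonseparable UHF algebras I: Dixmier's problem}, Adv. Math. 225 (2010), 1399--1430.

\bibitem{gk} S. Ghasemi, P. Koszmider, \emph{Noncommutative Cantor-Bendixson derivatives and scattered $C^*$-algebras}, arXiv:1611.00221.

\bibitem{jensen} H. E. Jensen, \emph{Scattered $C^*$-algebras}, Math. Scand. 41 (1977), 308--314.

\bibitem{kadison} R. V. Kadison, \emph{Order properties of bounded self-adjoint operators}, Proc. Amer. Math. Soc. 2 (1951), 505--510.

\bibitem{kumjian} A. Kumjian, \emph{On certain Cuntz--Pimsner algebras}, Pacific J. Math. 217 (2004), 275--289.

\bibitem{ped72} G. K. Pedersen, \emph{Applications of weak$^*$ semicontinuity in $C^*$-algebra theory}, Duke Math. J. 39 (1972), 431--450.

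\bibitem{pedersen} G. K. Pedersen, \emph{$C^*$-algebras and their automorphism groups}, London Math. Soc. Monographs 14, Academic Press, 1979.

\bibitem{pettis} B. J. Pettis, \emph{On integration in vector spaces}, Trans. Amer. Math. Soc. 44 (1938), 277--304.

\end{thebibliography}

\end{document}
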